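# Optimal Bounded Orderings of Amenable Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every infinite amenable group is orbit equivalent to $\mathbb Z$, so its elements can be listed as a bi-infinite sequence in an invariant random way. We ask how well such a list can respect the word metric. Delabie, Koivisto, Le Maître and Tessera showed that isoperimetry limits how close neighbours can be in the list. They raised the question of how sharp this obstruction is, and matching constructions were known for particular families of groups.

We solve this problem for all finitely generated amenable groups. We construct one ordering in which consecutive elements are at distance at most $3$ and the gap between neighbours has the tail predicted by the Følner function. We deduce an exact criterion: if the group is not virtually cyclic and $\varphi$ is sublinear, a $\varphi$-integrable orbit equivalence to $\mathbb Z$ exists if and only if $\sum_k 2^{-k}\varphi(\mathrm{Fol}(2^k))<\infty$. The construction applies the even-odd trick for Gray codes to a nested family of connected layers.

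**Keywords:** Orbit equivalence, amenable group, Følner function, Gray code, space-filling curve

## 1 Introduction

The Hilbert curve lists the points of a grid with two useful properties: consecutive points are adjacent, and most adjacent points are close in the list. We study orderings with both properties when the grid is replaced by a Cayley graph of a finitely generated group $\Gamma$, with generating set $S$.

The setting is that of quantitative orbit equivalence [DKLT22]. A *coupling* is a free probability-measure-preserving action of $\Gamma$ on a space $(X,\mu)$, together with a measure-preserving bijection $T$ that has the same orbits. Its *cocycle* $c$ is defined by $x\cdot g=T^{c(x,g)}x$. Thus $T$ lists each orbit, and $|c(x,s)|$, for $s\in S$, is the gap between two neighbours in the list. An infinite group admits a coupling exactly when it is amenable [OW80].

Our first goal is to determine how small these gaps can be. A *gauge* is a non-decreasing function $\varphi:[1,\infty)\to(0,\infty)$ such that $\varphi(t)/t$ is non-increasing. A coupling is *$\varphi$-integrable* if $\int\varphi(|c(x,s)|)\,d\mu<\infty$ for all $s\in S$. By [DKLT22], this forces $\varphi=O(j)$, where $j$ is the isoperimetric profile of $\Gamma$. That paper asks whether $j$ itself can be attained, and Correia [Cor25] showed that it cannot under regularity assumptions on $j$. It remained to decide which gauges are attainable for a general group, and even whether one can always come close to $j$.

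Our second goal is to attain these gauges with a *$k$-bounded* coupling, meaning that $Tx$ is always at distance at most $k$ from $x$. Such a coupling is $(\varphi,\mathrm L^\infty)$-integrable in the terminology of [DKLT22].

**Contributions.** We achieve both goals with a single coupling. Write $\mathrm{Fol}(n)$ for the least size of a nonempty set whose boundary is at most $1/n$ times its size. We exclude virtually cyclic groups, where a periodic ordering makes the cocycle bounded.

**Theorem 1.1.** *Let $\Gamma$ be a finitely generated amenable group that is not virtually cyclic.*

**a.** *There is a $3$-bounded coupling such that, for all $s\in S$ and $n\ge1$,*
$$\mu\{x:\ |c(x,s)|\ge 2\,\mathrm{Fol}(n)\}=O(1/n).$$

**b.** *For every gauge $\varphi$, the following are equivalent:*

1. *some coupling is $\varphi$-integrable;*
2. $\sum_{k\ge0}2^{-k}\varphi(\mathrm{Fol}(2^k))<\infty$*;*
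3. *the coupling of Item a is $\varphi$-integrable.*

**c.** *No coupling is $j$-integrable. The coupling of Item a satisfies $\mu\{x: j(|c(x,s)|)\ge n\}=O(1/n)$, so it is $j/\log^{1+\varepsilon}(2+j)$-integrable for every $\varepsilon>0$.*

For instance, if $\Gamma$ has polynomial growth of degree $D\ge2$, a gauge growing like $t^{1/D}/(\log t)^a$ is attainable exactly when $a>1$. If $\mathrm{Fol}(n)=e^{\Theta(n)}$, as for lamplighter groups over $\mathbb Z$ and polycyclic groups of exponential growth, the same holds for $\log t/(\log\log t)^a$. In every case, requiring $3$-boundedness costs nothing.

**Related work.** Nearly optimal couplings are built in [DKLT22] from Følner tilings, for groups including $\mathbb Z^D$, the Heisenberg group and lamplighter groups. Escalier [Esc24] treats diagonal products with prescribed profile. To our knowledge, the sufficiency of the criterion in Item b was not known for general amenable groups, even without boundedness. Its necessity refines [DKLT22, Cor25], and we need no regularity assumption.

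Bounded orderings have been studied separately, with no estimate on the gaps. Seward [Sew14] obtained them for groups with one or two ends, and Carrasco-Vargas [CV23] did so with the bound $3$. Georgakopoulos and Lehner [GL21] obtained invariant ones with the bound $3$ in amenable groups. Item a adds the optimal tail to their theorem.

Our strategy comes from the work of Amarilli, David, Francis, Marsault, Monet and Strozecki on ordering the walks of a graph [ADF+26]. They replace the obvious partition by length with a partition into finite *connected* layers. The even-odd trick [Sek60, Kar68] then orders each layer with bound $3$, whatever its shape. In our case the obvious partition is into Følner sets, and we replace it with nested connected layers. This nesting resembles the connected toasts of [BKS21]. The new difficulty is quantitative: making the layers connected must increase boundaries by only a constant factor, even when $\Gamma$ is not finitely presented.

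**Outline.** Section 2 fixes notation and states the results we cite. Section 3 constructs one layer. Section 4 nests the layers and proves the upper bounds of Theorem 1.1. Section 5 proves the lower bounds, and Section 6 lists further questions.

## 2 Preliminaries

Throughout, $\Gamma$ is as in Theorem 1.1, the generating set $S$ is finite and symmetric with $1\notin S$, and $d=|S|$. Implied constants depend only on $\Gamma$ and $S$. Actions are on the right, and we ignore null sets.

### 2.1 Classical Group Definitions

The **Cayley graph** joins $g$ to $gs$ for $s\in S$. We write $\mathrm{Ball}(\rho)$ for its ball of radius $\rho$ around $1$. A set is **connected** if it induces a connected subgraph. For a finite set $A$, let
$$\partial A=\{(g,s)\in A\times S: gs\notin A\},\qquad b(A)=|\partial A|.$$
The function $b$ is invariant under left translation, subadditive under unions, and additive over connected components.

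For real $n,r\ge1$, the **Følner function** and the **isoperimetric profile** are
$$\mathrm{Fol}(n)=\min\{|A|:A\ne\emptyset,\ b(A)\le|A|/n\},\qquad j(r)=\max_{1\le|A|\le r}\frac{|A|}{b(A)}.$$
Amenability says that $\mathrm{Fol}$ is finite. We have $j(r)\ge n$ if and only if $r\ge\mathrm{Fol}(n)$. A set attaining $\mathrm{Fol}(n)$ is connected, since otherwise one of its components would be a smaller witness.

### 2.2 Growth and Isoperimetry

If $|\mathrm{Ball}(\rho)|\ge2|A|$, then $b(A)\ge|A|/(2\rho)$ [CS93]. As $\Gamma$ is not virtually cyclic, its growth is at least quadratic [WD84]. Hence there is $\kappa>0$ such that
$$b(A)\ge\kappa\sqrt{|A|}\qquad\text{for every finite }A\subseteq\Gamma. \tag{1}$$

If $\Gamma$ is virtually nilpotent, then $|\mathrm{Ball}(\rho)|=\Theta(\rho^D)$ for some integer $D\ge2$ [Bas72]. In that case $\mathrm{Fol}(n)=\Theta(n^D)$. The lower bound comes from [CS93], and the upper bound from a ball whose radius of order $n$ is chosen by pigeonhole.

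For the other groups we use the following result, in Section 5 only.

**Theorem 2.1** ([BGT12, Corollary 11.2])**.** *For every $L\ge1$ there is $\rho$ such that, if a finite set $A\supseteq\mathrm{Ball}(\rho)$ satisfies $|A\cdot A|\le L|A|$, then $\Gamma$ is virtually nilpotent.*

## 3 Cells and Backbones

A partition of a connected set into small cells does not directly give a bounded ordering, because one may need to cross a cell many times to reach the others. We therefore set aside a connected *backbone* from which all the remaining pieces hang.

**Proposition 3.1.** *There is a constant $M\ge1$ with the following property. Let $W$ be a finite connected set, let $o\in W$, and let $n\ge1$. There are a connected set $B$ with $o\in B\subseteq W$ and a partition $\mathcal Q$ of $W\setminus B$ such that:*

**a.** *each $Q\in\mathcal Q$ is connected, is adjacent to $B$, and has size at most $2\,\mathrm{Fol}(n)$;*

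**b.** $|B|+\sum_{Q\in\mathcal Q}b(Q)\le M\big(b(W)+|W|/n\big)$*.*

We first construct the cells, then bound the cost of joining points inside a cell, and finally choose which points to join.

### 3.1 Cutting into Cells

The next lemma uses the standard random-order argument, as in [Bro97].

**Lemma 3.2.** *For $n\ge1$, every finite set $W$ has a partition $\mathcal P$ into connected sets of size at most $\mathrm{Fol}(n)$ such that $\sum_{P\in\mathcal P}b(P)\le b(W)+2|W|/n$.*

*Proof.* Let $F$ attain $\mathrm{Fol}(n)$, and let $b_s$ be the number of $f\in F$ with $fs\notin F$. Order uniformly at random the finitely many $g$ such that $gF$ meets $W$. Assign each $x\in W$ to the first $g$ with $x\in gF$.

Suppose that $x,xs\in W$. There are at least $|F|$ elements $g$ for which $gF$ contains one of these two points, and $b_s+b_{s^{-1}}$ for which it contains exactly one. So the points are separated with probability at most $(b_s+b_{s^{-1}})/|F|$.

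Summing over $x$ and $s$, the expected number of separated pairs is at most $2|W|b(F)/|F|\le2|W|/n$. Fix an order that does no worse, and split the parts into their components. ∎

### 3.2 Joining Points Inside a Cell

Cells may have any shape. We show that their thin portions, which are expensive to cross, are paid for by their boundary.

**Lemma 3.3.** *Let $P$ be a finite connected set, let $Z\subseteq P$ be nonempty, and let $R\ge1$. Then $Z$ lies in a connected subset of $P$ of size $O\big(|Z|R+|P|/R+b(P)\big)$.*

*Proof.* We may assume that $R$ is an integer. Let $A(x,u)$ be the ball of radius $u$ around $x$ *in the subgraph induced by $P$*. For $A\subseteq P$, let $e(A)$ count the pairs $(g,s)\in\partial P$ with $g\in A$, and put $m(A)=e(A)+|A|/R$. The function $m$ is additive, and $m(P)=b(P)+|P|/R$.

The following alternative between volume and boundary is familiar from diameter estimates such as [Top08].

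**Claim 3.4.** *For every $x\in P$ there is $u\in\{0,\dots,R\}$ with $u+1=O\big(m(A(x,u))\big)$.*

*Proof of Claim 3.4.* Write $A_u=A(x,u)$ and $A_{-1}=\emptyset$. A pair in $\partial A_u$ either lies in $\partial P$ or starts in $A_u\setminus A_{u-1}$. By (1),
$$\kappa\sqrt{|A_u|}\le e(A_u)+d\,(|A_u|-|A_{u-1}|).$$
Thus $e(A_u)\le\frac\kappa2\sqrt{|A_u|}$ implies
$$\sqrt{|A_u|}-\sqrt{|A_{u-1}|}\ \ge\ \frac{|A_u|-|A_{u-1}|}{2\sqrt{|A_u|}}\ \ge\ \frac{\kappa}{4d}.$$
If this hypothesis holds for all $u\le R$, then $(R+1)^2=O(|A_R|)$, and we take $u=R$. Otherwise, take the first $u$ for which it fails. Then $\sqrt{|A_u|}\ge\max(1,\kappa u/4d)$ and $e(A_u)>\frac\kappa2\sqrt{|A_u|}$, which gives the claim. ◁

Let $\mathcal T$ be a tree inside $P$ that contains $Z$ and has as few edges as possible. Call a vertex of $\mathcal T$ *special* if it is in $Z$ or has degree at least $3$. All leaves lie in $Z$. So $\mathcal T$ is a single vertex or a union of fewer than $2|Z|$ paths with special ends and no special inner vertex.

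Call a vertex *remote* if its distance in $\mathcal T$ from every special vertex exceeds $2R$. There are $O(|Z|R)$ vertices that are not remote.

**Claim 3.5.** *If $x$ is remote and $u\le R$, then $A(x,2u)$ contains at most $4u+1$ vertices of $\mathcal T$.*

*Proof of Claim 3.5.* Exactly $4u+1$ vertices are within distance $2u$ of $x$ in $\mathcal T$. Let $z$ be any other vertex of $\mathcal T$. Delete the first $2u+1$ edges of the path of $\mathcal T$ from $x$ to $z$, together with the $2u$ vertices between them, none of which is special. Two trees remain. They cover $Z$, and one contains $x$ while the other contains $z$. Any path in $P$ from $x$ to $z$ reconnects them, so by minimality it has at least $2u+1$ edges. ◁

Give each remote vertex the ball supplied by Claim 3.4. Go through these balls by decreasing radius, keeping each one that is disjoint from those already kept. Every remote vertex then lies in $A(x,2u)$ for some kept ball $A(x,u)$. By the two claims, the number of remote vertices is at most
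$$\sum_{\text{kept}}(4u+1)=O\Big(\sum_{\text{kept}}m(A(x,u))\Big)=O(m(P)).\qquad∎$$

### 3.3 Building the Backbone

Reaching every cell could be too expensive, as a large cell may have many tiny neighbours. We let each cell absorb its smallest neighbours and reach only the others.

*Proof of Proposition 3.1.* Put $r=\mathrm{Fol}(n)$, take $\mathcal P$ from Lemma 3.2, and let $\beta=\sum_{P\in\mathcal P}b(P)$. Choose a spanning tree of the adjacency graph of the cells, rooted at the cell containing $o$. Represent each of its edges by an edge of the Cayley graph.

The *entrance* of a cell is its endpoint of the edge to its parent, and the entrance of the root is $o$. The *port* of a child of $P$ is the endpoint in $P$ of the edge to that child. Let $P^\downarrow$ be the union of $P$ and its descendants. Call $P$ *heavy* if $|P^\downarrow|>r$, and *light* otherwise.

We define *active* cells from the top down, starting with the root. Let $P$ be active, with children $P_1,P_2,\dots$ sorted so that the sizes $w_i=|P_i^\downarrow|$ are non-increasing. Let $N\ge0$ be least such that $\sum_{i>N}w_i\le r$. We declare $P_1,\dots,P_N$ active, and define the *block* of $P$ to be $P\cup\bigcup_{i>N}P_i^\downarrow$. The blocks are connected, have size at most $2r$, and partition $W$.

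Let $h=h(P)$ be the number of heavy children of $P$, so that $h\le N$. Inside each active cell $P$, we apply Lemma 3.3 at most twice.

*Heavy children.* We join the entrance to the ports of $P_1,\dots,P_h$, using $R=\sqrt{|P|}$. By (1), the size of the resulting set is
$$O\big((h+1)\sqrt{|P|}+b(P)\big)=O\big(\max(h-1,0)\sqrt r+b(P)\big).$$
The heavy cells, if any, form a subtree containing the root. The sum of $\max(h(P)-1,0)$ is at most the number of leaves of this subtree. For these leaves $P$, the sets $P^\downarrow$ are disjoint unions of cells, do not meet each other, and satisfy $b(P^\downarrow)\ge\kappa\sqrt r$. So there are $O(\beta/\sqrt r)$ leaves, and the total size is $O(\beta)$.

*Light children.* If $N>h$, we also join the entrance to the ports of $P_{h+1},\dots,P_N$, using $R=\sqrt{w_N}$. The size is $O\big((N-h)\sqrt{w_N}+r/\sqrt{w_N}+b(P)\big)$. Minimality of $N$ gives $\sum_{i\ge N}w_i>r$. Since the $w_i$ are sorted,
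$$(N-h)\sqrt{w_N}\le\sum_{h<i\le N}\sqrt{w_i},\qquad \frac r{\sqrt{w_N}}\le\sum_{i\ge N}\sqrt{w_i}.$$
By (1), the size is therefore $O\big(b(P)+\sum_{i>h}b(P_i^\downarrow)\big)$. Here $P$ is heavy and the $P_i$ with $i>h$ are light. Over all light children of heavy cells, the sets $P_i^\downarrow$ are pairwise disjoint. The total size is again $O(\beta)$.

Let $B$ be the union of all these sets. It is connected, contains $o$, meets every block, and has size $O(\beta)$. Let $\mathcal Q$ consist of the components that remain in each block after removing $B$. Item a holds because each block is connected and meets $B$.

Finally, a pair in $\partial Q$ either leaves a block or ends in $B$. Hence $\sum_Q b(Q)\le\beta+d|B|$, and Item b follows from Lemma 3.2. ∎

## 4 Layers and Upper Bounds

We now iterate Proposition 3.1, with the backbones as layers. Each iteration can multiply the boundary by $M$, so we separate consecutive scales by the larger factor $K=2M$.

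### 4.1 The Even-Odd Trick

We need a form of the trick of [Sek60, Kar68] that keeps subtrees together.

**Lemma 4.1.** *The vertices of a finite rooted tree can be ordered so that consecutive vertices are at distance at most $3$, and each vertex forms an interval with its descendants.*

*Proof.* We show by induction that the ordering can also start at the root and end within distance $1$ of it. List the root, followed by the reversed ordering of each child's subtree in turn. Each reversed ordering starts within distance $1$ of the child and ends at the child. The first junction therefore has length at most $2$, and the others have length at most $3$. ∎

### 4.2 Ordering a Følner Set

**Proposition 4.2.** *Let $\ell\in\mathbb N$, and let $W$ attain $\mathrm{Fol}(K^\ell)$. There is an ordering of $W$ such that:*

**a.** *consecutive elements are at distance at most $3$;*

**b.** *for each $k\in\{0,\dots,\ell\}$, all but $O(|W|/K^k)$ pairs $(x,s)\in W\times S$ satisfy $xs\in W$, with the positions of $x$ and $xs$ differing by less than $2\,\mathrm{Fol}(K^k)$.*

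*Proof.* We define families $\mathcal Q_\ell,\dots,\mathcal Q_0$ of disjoint connected sets, each set $Q$ having a root $o(Q)$. Start with $\mathcal Q_\ell=\{W\}$ and any root.

Given $\mathcal Q_{k+1}$, apply Proposition 3.1 to each $Q\in\mathcal Q_{k+1}$, with its root and with $n=K^k$. This gives a backbone $B(Q)$ and some pieces. For each piece, choose one edge joining it to $B(Q)$, and let its root be the endpoint of this edge in the piece. Let $\mathcal Q_k$ be the family of all the pieces.

Put $\beta_k=\sum_{Q\in\mathcal Q_k}b(Q)$ and $\gamma_k=\sum_{Q\in\mathcal Q_{k+1}}|B(Q)|$. We have $\beta_\ell\le|W|/K^\ell$ and
$$\beta_k+\gamma_k\le M\big(\beta_{k+1}+|W|/K^k\big).$$
As $K=2M$, downward induction gives
$$\beta_k+\gamma_k\le 2M|W|/K^k\qquad(0\le k<\ell).\tag{2}$$

Take a spanning tree of each backbone and of each member of $\mathcal Q_0$, and add the chosen edges. The result is a spanning tree of $W$, which we root at $o(W)$. Each $Q\in\mathcal Q_k$ consists exactly of $o(Q)$ and its descendants. Order this tree by Lemma 4.1. Then Item a holds, and each $Q\in\mathcal Q_k$ is an interval of size at most $2\,\mathrm{Fol}(K^k)$.

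A pair $(x,s)$ can therefore violate Item b only if it lies in $\partial Q$ for some $Q\in\mathcal Q_k$, or if $x$ lies in a backbone counted by some $\gamma_i$ with $i\ge k$. By (2), the number of such pairs is at most $\beta_k+d\sum_{i\ge k}\gamma_i=O(|W|/K^k)$. ∎

### 4.3 Upper Bounds

*Proof of Theorem 1.1, Item a.* Let $\Gamma$ act on the compact space $\Omega=\mathrm{Ball}(3)^\Gamma$ by $(\omega\cdot g)(h)=\omega(gh)$. Each $\omega$ defines a successor map $\sigma_\omega(g)=g\,\omega(g)$ on $\Gamma$, and $\sigma_{\omega\cdot g}(h)=g^{-1}\sigma_\omega(gh)$.

For each $\ell$, let $x_1,\dots,x_N$ be the ordering from Proposition 4.2. Define $\omega_\ell(x_i)=x_i^{-1}x_{i+1}$ for $i<N$, and $\omega_\ell=1$ elsewhere. Let $\nu_\ell$ be the law of $\omega_\ell\cdot x_i$ for uniform $i$, and let $\nu$ be a weak limit point of these laws. It is invariant, since $b(W)/|W|\to0$.

The event that $1$ has exactly one preimage under $\sigma_\omega$ is clopen. Its $\nu_\ell$-probability is at least $1-2/N$, and $N\to\infty$ by (1). By invariance, $\sigma_\omega$ is $\nu$-almost surely a bijection.

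For $s\in S$ and $k\in\mathbb N$, consider the event
$$\sigma_\omega^i(1)=s\ \text{ or }\ \sigma_\omega^i(s)=1\qquad\text{for some }0\le i<2\,\mathrm{Fol}(K^k).\tag{3}$$
It is also clopen. By Proposition 4.2, it fails with probability $O(K^{-k})$ under every $\nu_\ell$ with $\ell\ge k$, and hence under $\nu$. Letting $k\to\infty$ and using invariance, we find that almost surely the two ends of every edge lie in the same orbit of $\sigma_\omega$. Thus $\sigma_\omega$ has a single, infinite orbit.

To make the action free, let $(X,\mu)$ be the product of $(\Omega,\nu)$ with a Bernoulli shift of $\Gamma$ over $[0,1]$. For $x\in X$ with first coordinate $\omega$, put $Tx=x\cdot\omega(1)$. Then $T(x\cdot g)=x\cdot\sigma_\omega(g)$, so $T$ is a bijection with the same orbits as $\Gamma$. It preserves $\mu$ because it is given piecewise by elements of $\Gamma$, and it is $3$-bounded by construction.

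On the event (3) we have $|c(x,s)|<2\,\mathrm{Fol}(K^k)$. Given $n\ge1$, choose $k$ with $K^k\le n<K^{k+1}$ to obtain the stated bound. ∎

From now on, write $F_k=\mathrm{Fol}(2^k)$. A gauge satisfies $\varphi(2t)\le2\varphi(t)$, so this coupling has
$$\int\varphi(|c(x,s)|)\,d\mu\le\varphi(2F_0)+\sum_{k\ge0}\varphi(2F_{k+1})\,\mu\{|c(x,s)|\ge2F_k\}=O\Big(\sum_{k\ge0}2^{-k}\varphi(F_k)\Big).$$
This proves $2\Rightarrow3$ in Item b of Theorem 1.1. The implication $3\Rightarrow1$ is trivial.

## 5 Følner Growth and Lower Bounds

Isoperimetry gives one constraint on the cocycle at each scale. To add up these constraints, we first show that the Følner function grows at least quadratically between any two scales.

### 5.1 Growth of the Følner Function

**Proposition 5.1.** *There is $\eta\in(0,1]$ such that $\mathrm{Fol}(\lambda n)\ge\eta\lambda^2\,\mathrm{Fol}(n)$ for all $\lambda,n\ge1$.*

*Proof.* For virtually nilpotent groups this follows from Section 2.2, so assume that $\Gamma$ is not virtually nilpotent. Fix $L$ large enough that $m=\lceil4\ln L\rceil+1$ satisfies $(3m)^2\le L/9$. Note that $(3/4)^{m-1}\le1/L$. We show that, for all large $n$,
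$$\mathrm{Fol}(n/3m)\le 9\,\mathrm{Fol}(n)/L\le\mathrm{Fol}(n)/(3m)^2.\tag{4}$$
The proposition follows by iterating (4) and adjusting $\eta$ for bounded $n$.

Let $F$ attain $\mathrm{Fol}(n)$, and put $\delta(g)=|Fg\setminus F|/|F|$. Then $\delta(gh)\le\delta(g)+\delta(h)$, and $\delta(s)\le1/n$ for $s\in S$. Counting pairs of elements of $F$ gives
$$\sum_{g\in\Gamma}(1-\delta(g))=|F|.\tag{5}$$
The set $\Sigma=\{g:\delta(g)\le1/4\}$, a symmetry set in the sense of [TV06], contains $\mathrm{Ball}(n/4)$. Since $\delta\le1/2$ on $\Sigma\cdot\Sigma$, equation (5) gives $|\Sigma\cdot\Sigma|\le2|F|$. For large $n$, Theorem 2.1 therefore yields $|\Sigma|\le2|F|/L$.

Choose $\mathbf f=(f_1,\dots,f_m)$ uniformly in $F^m$, and let
$$A(\mathbf f)=\{g: f_ig\in F\text{ for all }i\}.$$
This set contains $1$. By (5),
$$\mathbb E|A|=\sum_g(1-\delta(g))^m\le|\Sigma|+(3/4)^{m-1}|F|\le3|F|/L.$$

Next, partition $F^m$ into the classes $\{\mathbf fg:g\in A(\mathbf f)\}$. Since $A(\mathbf fg)=g^{-1}A(\mathbf f)$, the ratio $b(A)/|A|$ is constant on each class. It equals the average, over $\mathbf f'$ in the class, of the number of $s\in S$ with $\mathbf f's\notin F^m$. Hence
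$$\mathbb E\big[b(A)/|A|\big]\le m\,b(F)/|F|\le m/n.$$
By Markov's inequality, some $\mathbf f$ satisfies both $|A|\le9|F|/L$ and $b(A)/|A|\le3m/n$. This proves (4). ∎

### 5.2 Lower Bounds

Fix any coupling, and put $Y(x)=\max_{s\in S}|c(x,s)|\ge1$. The following constraint is a form of the isoperimetric obstruction of [DKLT22].

**Lemma 5.2.** *For every $k\ge0$, we have $\int\min(1,Y/F_k)\,d\mu\ge2^{-k}/(2d)$.*

*Proof.* Let $R=F_k-1$. As $F_k\ge2$, we have $R\ge F_k/2$. For $x\in X$, let $A_x=\{g:0\le c(x,g)<R\}$. This set has $R$ elements, so $b(A_x)>2^{-k}R$. On the other hand,
$$b(A_x)=\sum_{s\in S}\sum_{i=0}^{R-1}\mathbf 1\big[\,i+c(T^ix,s)\notin[0,R)\,\big].$$
Since $T$ preserves $\mu$, the integral of this expression is $\sum_s\int\min(R,|c(x,s)|)\,d\mu$. This is at most $dR\int\min(1,Y/R)\,d\mu\le2dR\int\min(1,Y/F_k)\,d\mu$. ∎

*Proof of $1\Rightarrow2$ in Theorem 1.1, Item b.* Assume that $\int\varphi(Y)\,d\mu<\infty$, and put $a_k=2^{-k}\varphi(F_k)$. As $\varphi$ is a gauge,
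$$\varphi(F_k)\min(1,y/F_k)\le\varphi(y)\qquad(y\ge1).\tag{6}$$
By Lemma 5.2, the sequence $(a_k)$ is bounded.

We use a standard envelope argument to retain only well-separated scales. Call $k$ *dominant* if $a_k\ge2^{-|k-i|/2}a_i$ for all $i$. For any $i$, an index $k$ maximizing $2^{-|k-i|/2}a_k$ exists, is dominant by the triangle inequality, and satisfies $a_i\le2^{-|k-i|/2}a_k$. Therefore
$$\sum_i a_i=O\Big(\sum_{k\text{ dominant}}a_k\Big).$$

If $k<i$ are both dominant, then
$$2^{(i-k)/2}\le\frac{\varphi(F_i)}{\varphi(F_k)}\le2^{3(i-k)/2}.$$
Proposition 5.1 gives $F_i\ge\eta\,4^{i-k}F_k$, so also
$$\frac{\varphi(F_i)}{F_i}\le\eta^{-1}2^{-(i-k)/2}\,\frac{\varphi(F_k)}{F_k}.$$

Now fix $y\ge1$ and sum the left side of (6) over dominant $k$. The terms with $F_k\le y$ increase geometrically, so their sum is at most a constant times the last one. The terms with $F_k>y$ decay geometrically, so their sum is at most a constant times the first one. By (6), the whole sum is $O(\varphi(y))$.

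Substituting $y=Y(x)$, integrating, and applying Lemma 5.2, we obtain
$$\sum_{k\text{ dominant}}a_k=O\Big(\int\varphi(Y)\,d\mu\Big)<\infty.\qquad∎$$

*Proof of Theorem 1.1, Item c.* Let $R\ge r\ge1$, and put $n=\max(1,2j(r))$ and $\lambda=\sqrt{R/(\eta r)}$. Then $\mathrm{Fol}(n)>r$, so Proposition 5.1 gives $\mathrm{Fol}(\lambda n)>R$, that is, $j(R)<\lambda n$. As $j\ge1/d$, this shows that
$$j(R)=O\big(\sqrt{R/r}\;j(r)\big).\tag{7}$$

The function $\varphi(t)=\sup_{r\ge1}j(r)\min(1,t/r)$ is thus a gauge with $j\le\varphi=O(j)$. It satisfies $\varphi(F_k)\ge2^k$, so its series diverges. By Item b, no coupling is $j$-integrable.

By (7), there is a constant $C$ such that, for $n\ge1$, the inequality $j(t)\ge Cn$ implies $t\ge2$ and $j(t/2)\ge n$, hence $t\ge2\,\mathrm{Fol}(n)$. The tail bound now follows from Item a. Summing it over dyadic ranges of $j(|c(x,s)|)$ gives the last assertion. ∎

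## 6 Conclusion and Future Directions

We have shown that the Følner function determines exactly which gauges are attainable by an orbit equivalence from an amenable group to $\mathbb Z$. One $3$-bounded coupling attains all of them. The proof combines connected layers and the even-odd trick with a linear bound on the cost of connectivity.

Three questions remain. First, our action is obtained by compactness, and we do not know whether Item a of Theorem 1.1 holds for every free action of $\Gamma$. Second, we do not know whether the bound $3$ can be lowered to $2$ while keeping the optimal tail. Third, one can ask for a similar criterion when $\mathbb Z$ is replaced by another amenable group. Our method does not address this, because the even-odd trick produces only linear orders.
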